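\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\CC}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathcal N}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{\bf Critical Percolation Exploration Path and $SLE_6$:\\
the Optimal Uniform Exponent of Convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The exploration path of critical site percolation on the triangular lattice is known to converge to chordal $SLE_6$. We determine the exponent of this convergence, uniformly over domains. In every lattice polygon made of $N$ triangles, the whole path can be coupled with $SLE_6$ so that the expected distance between the two curves is $O(N^{6/13}\log N)$ lattice spacings. In some polygons no coupling does better than $cN^{6/13}$. For mesh $\delta$ and diameter at most one, the worst-case Wasserstein and Prokhorov distances are $\delta^{1/13}$ and $\delta^{1/19}$, up to one logarithmic factor. For the homotopy class of the path in the punctured plane we obtain a total variation bound that is sharp up to a constant.
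\end{abstract}

\noindent{\bf Keywords:} percolation, SLE, rate of convergence, coupling, Cardy's formula, triangular lattice.

\noindent{\bf AMS Subject Classification:} 60K35, 60J67, 82B43, 30C35.

\section{Synopsis}

Camia and Newman~\cite{cn} proved that in Jordan domains the percolation exploration path converges to $SLE_6$, in the uniform metric $\dd$ on curves modulo reparametrization. Here we find how fast this happens when nothing is assumed about the shape of the domain. Let $D$ be any polygon made of $N$ triangles of the lattice of mesh one. Let $\gamma$ be its exploration path between two boundary points, and let $\gamma^*$ be chordal $SLE_6$ in $D$ between the same points. Theorem~\ref{upper} gives a coupling in which
\begin{equation}\label{main}
\PP\big(\dd(\gamma,\gamma^*)>r\log r\big)\le C\,N\,r^{-13/6}\qquad\text{for all }r\ge2,
\end{equation}
with an absolute constant $C$. Theorem~\ref{lower} shows that only the logarithm could be improved. The rates $\delta^{1/13}$ and $\delta^{1/19}$ follow (Corollary~\ref{rates}).

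The exponent has a simple explanation. There is room in $D$ for about $Nr^{-2}$ chambers of diameter $r$, each reached through a neck of microscopic width. If a chamber looks like a slit disc, both curves go deep into it with probability of order $r^{-1/6}$, but the two constants differ. The work is to show that no other source of error is larger.

The upper bound is proved in three parts. First, a function of the unexplored domain that is well approximated at all scales by the two simplest $SLE_6$ martingales is almost a martingale for the lattice exploration (Theorem~\ref{sewing}). Second, the $SLE_6$ probabilities of homotopy classes in a punctured plane are such functions, because the half-plane four-arm exponent exceeds $3$ (Lemma~\ref{regular}). This gives an error of $r^{-1/6}$ per puncture in total variation (Theorem~\ref{homotopy}). Third, the homotopy class determines the curve up to distance $Cr\log r$ with high probability (Lemma~\ref{pinning}). The logarithm enters only in this last part.

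\section{Introduction}

Schramm~\cite{schramm} identified $SLE_6$ as the only possible conformally invariant limit of the exploration path. Smirnov~\cite{smirnov} proved Cardy's formula and outlined how convergence of the path follows, and a detailed proof was given in~\cite{cn}; see also~\cite{werner}. Convergence has since been extended to rough domains~\cite{ks,karrila} and to the natural parametrization~\cite{hls}.

Schramm asked in~\cite{icm} for estimates on the speed of convergence. Power-law rates for Cardy's formula were obtained by Binder, Chayes and Lei~\cite{bcl}, and by Mendelson, Nachmias and Watson~\cite{mnw}, who reach every exponent below $1/6$ in piecewise analytic domains. The result closest to ours is that of Binder and Richards~\cite{br}, which builds on~\cite{bjk,viklund}. They couple the exploration path with $SLE_6$ at a power-law rate, up to a stopping time before the curves reach their target. Their estimate holds in conformal coordinates, and also in the Euclidean metric if the domain is H\"older. The exponent is not explicit, and in the Euclidean case it depends on the domain. By contrast, \eqref{main} concerns the entire curve in the Euclidean metric, is uniform over all domains, and has the optimal exponent. We do not know whether the logarithm can be removed. Nor do we determine the rate in a fixed smooth domain, which is presumably faster.

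Unlike~\cite{br}, we never couple the driving functions. We replace the $SLE_6$ by the lattice path one piece at a time, in the manner of Lindeberg. Several ingredients come from earlier work. Exploring in conformal semi-balls is the device of~\cite{cn}, whose theorem we also use for fixed polygons. The observable and its exact holomorphicity are due to Khristoforov and Smirnov~\cite{khs}, and estimating it by a Cauchy integral follows~\cite{mnw,bcl}. Reading off two moments of the driving process from an observable goes back to~\cite{lsw}. The telescoping over scales in Theorem~\ref{sewing} is of the kind used in the sewing lemma~\cite{gubinelli}. Exploring until only four interfaces remain is in the spirit of~\cite{gps}. Homotopy classes relative to a grid of punctures were used to compare loop models in~\cite{dkkmo}. Lemma~\ref{content} is a quantitative form of a lemma of Garban, Rohde and Schramm~\cite{grs}.

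Sections~\ref{defs} and~\ref{lattices} contain definitions and crossing estimates. Section~\ref{cardy} treats Cardy's formula and the driving process, and Section~\ref{classes} treats homotopy classes. The main results are in Section~\ref{convergence}. Three lemmas on conformal maps are proved in an appendix.

\section{Preliminary Definitions}\label{defs}

We write $\HH$ for the upper half-plane, $\DD$ for the unit disc, $B(x,r)$ for an open disc, and $A(x,r,R)$ for the annulus with center $x$ and radii $r<R$. The letters $c,C$, and the constants implicit in $O(\cdot)$ and $\asymp$, are positive and absolute unless a subscript says otherwise. The distance between two curves is
\[
\dd(\gamma_1,\gamma_2)=\inf\sup_{t\in[0,1]}|\gamma_1(t)-\gamma_2(t)|,
\]
the infimum being over increasing parametrizations.

We use Koebe's distortion theorems freely, as well as two forms of Beurling's estimate (see~\cite{pommerenke,lawler}). If $\phi$ maps $\DD$ conformally onto $\Omega$ and $X\subset\Omega$ is connected, then
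\begin{equation}\label{beurling}
\diam\phi^{-1}(X)\le C\big(\diam X/|\phi'(0)|\big)^{1/2}.
\end{equation}
Also, the harmonic measure of $\partial\Omega\setminus B(x,R)$ from $x$ is at most $C(\dist(x,\partial\Omega)/R)^{1/2}$.

A {\bf hull of radius $\rho$} is a relatively closed set $K\subset\HH\cap\overline{B(0,\rho)}$ such that $\HH\setminus K$ is a simply connected domain. Let $G$ map $\HH\setminus K$ onto $\HH$ with $G(z)=z+2t/z+O(|z|^{-2})$ at infinity. By~\cite[Sect.~3.4]{lawler},
\begin{equation}\label{hull}
0\le t\le\frac{\rho^2}2,\qquad|G(z)-z|\le3\rho,\qquad
\Big|G(z)-z-\frac{2t}z\Big|\le\frac{Ct\rho}{|z|^2}\quad\text{if }|z|\ge2\rho,
\end{equation}
and $G$ sends the boundary points lying in $\overline{B(0,\rho)}$ into $[-2\rho,2\rho]$.

\section{Lattices and Paths}\label{lattices}

\subsection{The Exploration Process}

Let $\T$ be the triangular lattice with sites $\mathbb Z+e^{i\pi/3}\mathbb Z$. A {\bf polygon} is the domain enclosed by a simple closed lattice path. A {\bf marked polygon} $(D,a,b)$ is a polygon together with the midpoints $a,b$ of two distinct boundary edges. The boundary sites on the counterclockwise arc from $a$ to $b$ are blue, the other boundary sites are yellow, and the interior sites are colored by independent fair coins. An {\bf interface} is a simple path through centers of triangles and midpoints of edges that meets only edges with endpoints of different colors. The {\bf exploration path} $\gamma$ is the interface from $a$ to $b$. We write $\gamma^*$ for the trace of chordal $SLE_6$ in $(D,a,b)$.

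Let $T_1,\dots,T_{n_*}$ be the closed triangles visited by $\gamma$, and let $a=a_0,\dots,a_{n_*}=b$ be the midpoints it visits. For $n<n_*$ let $D_n$ be the component of $D\setminus(T_1\cup\dots\cup T_n)$ adjacent to $b$, and put $D_{n_*}=\emptyset$. If the vertex of $T_n$ opposite to $a_{n-1}$ is interior to $D_{n-1}$, step $n$ reveals its color. Otherwise the step is forced, and it may cut off a polygon with monochromatic boundary. Given the first $n<n_*$ steps, the rest of $\gamma$ is the exploration path of the marked polygon $(D_n,a_n,b)$.

Throughout, $\eta$ is the reciprocal of an odd integer. A marked polygon of $\T$ is then also a marked polygon of the {\bf fine lattice} $\eta\T$, with exploration path $\gamma^\eta$. By the main theorem of~\cite{cn},
\begin{equation}\label{CN}
\gamma^\eta\to\gamma^*\quad\text{in distribution for the metric $\dd$, as }\eta\to0.
\end{equation}

\begin{remark}
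The external site boundary of a Jordan set in the sense of~\cite{cn} bounds a polygon, which has the same exploration path up to a half-edge at each end. We compare $\gamma$ with $SLE_6$ in the polygon itself, because the approximations allowed in~\cite{cn} may approach their limiting domain arbitrarily slowly.
\end{remark}

\subsection{Crossing Estimates}

Besides the Harris and BK inequalities and the Russo--Seymour--Welsh (RSW) bounds, we need two known facts (see~\cite{smirnov,cn,sw,werner}).
\begin{itemize}
\item[(P1)] For $1\le r\le R$, the probability that $A(x,r,R)$ is crossed by both a blue and a yellow path of $\T$ is at most $C(r/R)^{2/9}$. (The exact exponent is $1/4$.)
\item[(P2)] Fix a Jordan domain and two boundary arcs at extremal distance $\Lambda\ge1$. As the mesh tends to zero, the probability of a blue crossing between them tends to Cardy's formula, which is $\asymp e^{-\pi\Lambda/3}$. The upper limit of the probability of four disjoint monochromatic crossings is at most $Ce^{-10\pi\Lambda/3}$.
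\end{itemize}
For a conformal image of a semi-annulus, $e^{-\pi\Lambda}$ is the ratio of the radii.

\begin{lemma}\label{return}
Let $\beta$ be an interface in a polygon $\Omega$ of $\eta\T$ whose endpoints can be joined through $\Omega\cap B(x,u)$. If $\beta$ leaves $B(x,R)$, where $R>u+6\eta$, then a monochromatic path of interior sites crosses $A(x,u+3\eta,R-3\eta)$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a simple arc joining the endpoints through $\Omega\cap B(x,u)$. Some subarc of $\beta$ leaves $B(x,R)$ and meets $\lambda$ exactly at its two ends. With a piece of $\lambda$ it forms a Jordan curve, whose interior lies in $\Omega$. Outside $B(x,u+\eta)$, the sites bordering this subarc on its inner side are enclosed by the curve. They contain the required path.
\end{proof}

The next lemma is the source of the exponent $1/6$.

\begin{lemma}\label{sixth}
Let $\Omega$ be a polygon of $\T$ and let $\dist(x,\partial\Omega)\le w<R$. As $\eta\to0$, the upper limit of the probability that a monochromatic path of $\eta\T$ in $\Omega$ crosses $A(x,w,R)$ is at most $C(w/R)^{1/6}$.
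\end{lemma}

\begin{proof}
We may assume that $R/w$ is large. Remove from a large disc a thin channel that runs outside $\overline\Omega$ and stops at distance $5w/2$ from $x$. This gives a Jordan domain $\Omega'\supset\Omega\cup B(x,2w)$. Let $\phi:\DD\to\Omega'$ be conformal with $\phi(0)=x$. Then $|\phi'(0)|\asymp w$, and $\phi^{-1}(B(x,w))\subset B(0,1/2)$ by the Schwarz lemma. Take the discs $B(\xi_j,\ell_j)$ of Lemma~\ref{content}. The preimage of the path must cross one of the sets $\DD\cap A(\xi_j,\ell_j,1/2)$. By (P2), the upper limit is at most $C\sum_j\ell_j^{1/3}\le C(w/R)^{1/6}$.
\end{proof}

\section{Cardy's Formula and the Driving Process}\label{cardy}

\subsection{The Observable}

Let $\Omega$ be a polygon with $I$ interior sites, let $u_1,u_2,u_3$ be boundary midpoints in counterclockwise order, and put $\tau=e^{2\pi i/3}$. Join the center $c_T$ of each triangle $T$ of $\Omega$ to its three midpoints. The resulting plane graph is connected and has $I$ bounded faces. Hence, for every set $U$ of an even number of its vertices, exactly $2^I$ sets of edges have $U$ as their set of vertices of odd degree. We call them {\bf configurations with ends $U$}. If $U$ consists of boundary midpoints, they correspond bijectively to the colorings of the interior sites, with boundary colors that change at $U$.

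In a uniform configuration with ends $u_1,u_2,u_3,z$, where $z$ is a midpoint, a path links $z$ to exactly one $u_j$. Following~\cite{khs}, let $F(z)$ be the expectation of $\tau^j$, and put $F(u_j)=\tau^j$. For $z$ on the arc from $u_1$ to $u_2$ we have $F(z)=(1-p)\tau+p\tau^2$, where $p$ is the probability of a crossing from the arc $u_1z$ to the arc $u_2u_3$. The same holds on the other arcs. In particular $F$ moves monotonically around the triangle $\triangle$ with vertices $\tau^j$.

Let $\phi:\DD\to\Omega$ be conformal with $\phi(\tau^j)=u_j$, and put $\zeta=\phi^{-1}$ and $R=|\phi'(0)|$. Let $\Psi:\DD\to\triangle$ be the conformal map fixing each $\tau^j$. Its derivative is a constant times $(1-\zeta^3)^{-2/3}$.

\begin{theorem}\label{observable}
\emph{(a)} If $|\zeta(z)|\le\varrho<1$, then $|F(z)-\Psi(\zeta(z))|\le C_\varrho R^{-1/5}$.

\noindent\emph{(b)} The maximum of $|F-\Psi\circ\zeta|$ over boundary midpoints tends to zero as $R\to\infty$, uniformly in $(\Omega,u_1,u_2,u_3)$.
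\end{theorem}

Part (b) is Cardy's formula, essentially as in~\cite{khs}. We include its proof to cover our class of polygons.

\begin{proof}
We may assume that $R$ is large. Fix a triangle $T$ with midpoints $z_1,z_2,z_3$ in counterclockwise order, and take a uniform configuration with ends $u_1,u_2,u_3,c_T$. Switching the edge $c_Tz_k$ gives the configuration that defines $F(z_k)$. The three switches link $z_1,z_2,z_3$ to the same $u_j$, unless the configuration contains a \emph{tripod}, that is, three disjoint paths from $c_T$ to $u_1,u_2,u_3$. In that case they link $z_k$ to $u_{k+l}$ for some fixed $l$. Since $z_k-c_T$ is proportional to $\tau^k$, the values $F(z_k)$ are those of a complex affine function $F_T$, and $|F_T'|\le C\,\PP(\text{tripod})$.

Let $\beta$ be the path from $u_1$ to $u_2$ in some tripod. The remaining edges, apart from the third edge at $c_T$, form a configuration with prescribed ends in the graph with the vertices of $\beta$ deleted. There are as many of these as there are configurations without ends. So $\PP(\text{tripod})$ is at most the probability that the exploration path from $u_1$ to $u_2$ passes through $c_T$ and can be completed to a tripod. On that event, the sites bordering the leg to $u_1$ contain a blue path from $T$ to the arc $u_1u_2$ and a yellow path from $T$ to the arc $u_3u_1$. We stop both at their first boundary site, which is on the stated arc because neither path crosses the tripod. By symmetry, any two of the three arcs may be used.

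Let $d_T=\dist(c_T,\partial\Omega)$ and $\omega_T=1-|\zeta(c_T)|$, and let $\vartheta_T$ be the distance from $\zeta(c_T)$ to $\{1,\tau,\tau^2\}$. Two of the three arcs of $\partial\DD$ are at distance at least $c\vartheta_T$ from $\zeta(c_T)$. Thus~\eqref{beurling} and (P1) give
\begin{equation}\label{gradient}
|F_T'|\le C(R\vartheta_T^2)^{-2/9}.
\end{equation}

Let $z_0$ be the center of a triangle $T_0$ containing $z$, and let $\zeta_0=\zeta(z_0)$. Constants may now depend on $\varrho$. For $|\lambda|=1$ put
\[
q(\zeta)=\frac{\lambda-\bar\lambda\zeta}{(1-\zeta^3)(\zeta-\zeta_0)(1-\bar\zeta_0\zeta)},\qquad
k=\Big(\frac q{\Psi'}\circ\zeta\Big)\,\zeta'.
\]
By the residue theorem,
\begin{equation}\label{residue}
\sum_T\oint_{\partial T}(F_T-\Psi\circ\zeta)\,k\,dz
=\frac{2\pi i\,(\lambda-\bar\lambda\zeta_0)\,\big(F_{T_0}(z_0)-\Psi(\zeta_0)\big)}{(1-\zeta_0^3)(1-|\zeta_0|^2)\Psi'(\zeta_0)}.
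\end{equation}
On each side $e$ of each $T$, replace $F_T$ by its value at the midpoint. The difference has mean zero on $e$, so the error is at most $|F'_T|\inf_{v\in\CC}\int_e|k-v|\,|dz|$. We distinguish three cases.

If $|c_T-z_0|\le cR$, then $|k'|\le C(1+|c_T-z_0|)^{-2}$ on $\partial T$. These triangles contribute $O(R^{-2/9}\log R)$. For the others, if $d_T\ge10$, the estimates of Koebe and Cauchy give $|k'|\le C\vartheta_T^{-1/3}\omega_Td_T^{-2}$ on $T$. Finally let $d_T<10$. Near each boundary point $\Omega$ is a sector, and after opening it with a power map and reflecting, we may apply Koebe's theorem to $\zeta$. So $\zeta(\partial T)$ consists of boundedly many arcs, each uniformly bi-Lipschitz to a segment of length $\asymp\omega_T$. Hence $\int_{\partial T}|k||dz|\le C\vartheta_T^{-1/3}\omega_T$. By~\eqref{gradient} and Lemma~\ref{whitney}, the total error is $O(R^{-2/9}\log R)=O(R^{-1/5})$.

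After the replacement the interior edges cancel. The left side of~\eqref{residue} becomes
\begin{equation}\label{boundaryint}
\oint_{\partial\DD}(\hat F-\Psi)\,\frac q{\Psi'}\,d\zeta,
\end{equation}
where $\hat F$ is the step function given by the boundary values of $F$. On $\partial\DD$, the values $\hat F$ and $\Psi$ lie on the same side of $\triangle$, so $(\hat F-\Psi)/(i\zeta\Psi')$ is real. So is $\zeta^2q$. Therefore~\eqref{boundaryint} is real. As $\lambda$ varies, $\lambda-\bar\lambda\zeta_0$ takes every direction and has modulus at least $1-|\zeta_0|$. Choosing $\lambda$ to make the right side of~\eqref{residue} imaginary proves (a).

It follows that~\eqref{boundaryint} is $O(R^{-1/5})$ for every $\lambda$. Take any sequence with $R\to\infty$. By monotonicity, $\hat F$ converges pointwise along a subsequence, say to $F_\infty$. For $F_\infty$ the integral~\eqref{boundaryint} vanishes for all $\zeta_0\in\DD$. Since $(\zeta-\zeta_0)(1-\bar\zeta_0\zeta)=\zeta|\zeta-\zeta_0|^2$ on $\partial\DD$, this says that a Poisson integral vanishes identically. So $F_\infty=\Psi$ almost everywhere. Monotonicity of $\hat F$ and continuity of $\Psi$ now give (b).
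\end{proof}

\subsection{Approximate Martingales}

Fix a marked polygon $(D,a,b)$ and a conformal map $g:D\to\HH$ with $g(b)=\infty$. A {\bf state} is a marked polygon $s=(D_s,a_s,b)$ of $\T$ with $D_s\subset D$. There are finitely many states. Let $g_s:D_s\to\HH$ be conformal with $g_s\circ g^{-1}(z)=z+2t_s/z+O(|z|^{-2})$, and put $W_s=g_s(a_s)$. A {\bf heat polynomial} is a linear combination of $1$, $W$ and $W^2-6t$. This space is invariant under translations of $W$ and $t$. For $\rho>0$ define
\[
V_s(\rho)=g_s^{-1}\big(\HH\cap B(W_s,\rho)\big),\quad
x_s(\rho)=g_s^{-1}(W_s+i\rho),\quad
w_s(\rho)=\rho\,|(g_s^{-1})'(W_s+i\rho)|.
\]
Thus $V_s(\rho)$ is a conformal semi-ball, and $w_s(\rho)\asymp\dist(x_s(\rho),\partial D_s)$ is its Euclidean scale. Let $\N(s,\rho)$ be the set of states $s'$ with $D_{s'}\subset D_s$ and $(D_s\setminus D_{s'})\cup\{a_{s'}\}\subset\overline{V_s(\rho)}$. For $s'\in\N(s,\rho)$, \eqref{hull} and Koebe's theorems give
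\begin{align}
&V_{s'}(\rho')\subset V_s(5\rho+\rho'),\quad \N(s',\rho')\subset\N(s,5\rho+\rho')&&\text{for all }\rho',\label{nest}\\
&w_{s'}(\rho')\asymp w_s(\rho'),\quad|x_{s'}(\rho')-x_s(\rho')|\le Cw_s(\rho')&&\text{for }\rho'\ge\rho,\label{stable}\\
&w_{s'}(\rho')\ge c\,(\rho'/\rho)^2\,w_s(\rho)&&\text{for }\rho'\le\rho.\label{koebe}
\end{align}

Run the exploration from $s$, and call its successive states $s_0=s,s_1,\dots$ The {\bf exit time at scale $\rho$} is the first $n$ with $T_n\not\subset\overline{V_s(\rho)}$. We write $\Delta W$ and $\Delta t$ for increments measured from $s$.

\begin{lemma}\label{exit}
If $w=w_s(\rho)$ exceeds an absolute constant, the following hold.
\begin{itemize}
\item[\emph{(i)}] Up to and including the exit time, $s_n\in\N(s,2\rho)$.
\item[\emph{(ii)}] If $\alpha_0+\alpha_1\Delta W/\rho+\alpha_2(\Delta W^2-6\Delta t)/\rho^2$ is bounded by $1$ on $\N(s,\rho)$, then $|\alpha_1|,|\alpha_2|\le C$.
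\item[\emph{(iii)}] At the exit time, $\Delta W^2+\Delta t\ge c_0\rho^2$ for an absolute $c_0>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Normalize $\rho=1$ and $W_s=0$. By~\eqref{beurling}, a triangle meeting $\overline{V_s(1)}$ has a $g_s$-image of diameter $O(w^{-1/2})$. This gives (i). It also gives boundary midpoints $a'$ with $g_s(a')$ close to $\pm1/2$. Evaluating at $s$ and at the states $(D_s,a',b)$ proves (ii).

Let $n$ be the exit time. The map $G=g_{s_{n-1}}\circ g_s^{-1}$ belongs to a hull of radius $1$. Choose $p\in g_s(T_n)$ with $1<|p|<2$. By~\eqref{beurling} and~\eqref{hull}, $|G(p)-W_{s_n}|\le Cw^{-1/2}$ and $|G(p)-G((1+\eps)p)|\le C\eps^{1/2}$. Fix a small $\eps$. By~\eqref{hull} and a normal family argument, $G(z)-z\to0$ uniformly on $\{|z|\ge1+\eps\}$ as $\Delta t\to0$. So $|W_{s_n}|\ge1/2$ if $\Delta t$ is small enough.
\end{proof}

\begin{definition}
A function $f$ on $\N(s,30\rho)$ is {\bf $S$-regular at $(s,\rho)$} if $|f-f(s)|\le S$ and, for all $s'\in\N(s,2\rho)$ and $\rho'\le20\rho$, some heat polynomial is within $S(\rho'/\rho)^3$ of $f$ on $\N(s',\rho')$.
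\end{definition}

The next theorem passes from the observable to all regular functions without any loss in the exponent.

\begin{theorem}\label{sewing}
There is an absolute constant $w_0$ with the following property. Let $w=w_s(\rho)\ge w_0$, let $f$ be $S$-regular at $(s,\rho)$, and let $\nu$ be a stopping time not exceeding the exit time at scale $\rho$. Then
\[
|\EE f(s_\nu)-f(s)|\le CSw^{-1/5}.
\]
If $\nu$ is the exit time itself, then $\EE\Delta t\ge c\rho^2$.
\end{theorem}

\begin{proof}
With increments taken at time $\nu$, put
\[
\mathcal E=\rho^{-1}|\EE\Delta W|+\rho^{-2}|\EE(\Delta W^2-6\Delta t)|.
\]

\emph{Step 1: moments from the observable.} Normalize $\rho=1$ and $W_s=0$, and fix $L\ge10^4$. If $w$ is large in terms of $L$, there are a boundary midpoint $p$ and an interior midpoint $p'$ such that $y=g_s(p)$ and $z=g_s(p')$ are within distance $1$ of $L$ and $iL$. Let $F_n$ be the observable of $(D_{s_n},a_{s_n},p,b)$ at $p'$.

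Up to the exit time, $F_n$ is a martingale. Indeed, follow the path from $a_{s_n}$ in a uniform configuration. If the opposite vertex of the next triangle is interior, the two turns have equally many completions. Otherwise parity forces the path into the part containing $p,p',b$. In both cases the configuration in the new polygon is uniform.

Let $\Phi$ map $\HH$ conformally onto $\triangle$, sending $0,1,\infty$ to $\tau,\tau^2,1$, and put
\[
\varphi(s')=\Phi\Big(\frac{g_{s'}(p')-W_{s'}}{g_{s'}(p)-W_{s'}}\Big).
\]
Theorem~\ref{observable}(a) gives $|F_n-\varphi(s_n)|\le C_Lw^{-1/5}$. Let $\kappa$ be as in Lemma~\ref{expansion}(a), so that $|\kappa|\asymp1/L$. That lemma, applied at $s$ and at each $s'\in\N(s,2)$, shows that
\[
f_L=\frac{\varphi-\varphi(s)}\kappa-\Delta W-\frac13\Big(\frac1y+\frac1z\Big)(\Delta W^2-6\Delta t)
\]
is $CL^{-2}$-regular, with $f_L(s)=0$. Take expectations, and then imaginary and real parts. Since $|\im(1/z)|\asymp1/L$, we get
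\begin{equation}\label{reduce}
\mathcal E\le C_Lw^{-1/5}+CL\,|\EE f_L(s_\nu)|.
\end{equation}
In particular $\mathcal E\le C_Lw^{-1/5}+C/L$. We can therefore fix $w_0$ so that, for $w\ge w_0$, Lemma~\ref{exit} applies and $\mathcal E\le c_0/2$. Part (iii) of that lemma then gives
\begin{equation}\label{progress}
7\,\EE\Delta t\ge c_0\rho^2\big(\PP(\nu\text{ is the exit time})-\tfrac12\big),
\end{equation}
which proves the last assertion.

\emph{Step 2: regular functions from moments.} Let $M$ be the least constant such that $\mathcal E\le Mw^{-1/5}$ for all $s,\rho,\nu$ with $w\ge w_0$. It may depend on $D$, but it is finite, since $w\le C\diam D$. We claim that
\begin{equation}\label{sew}
|\EE f(s_\nu)-f(s)|\le C(M+1)Sw^{-1/5}.
\end{equation}
Put $\rho_k=2^{-k}\rho$. By~\eqref{koebe}, $w_{s_n}(\rho_k)\ge c_14^{-k}w$ for $n\le\nu$. Let $K$ be the largest $k\ge0$ with $c_14^{-k}w\ge w_0$. If there is none, \eqref{sew} is trivial.

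We partition $[0,\nu]$ into intervals of levels $0,\dots,K$. At level $0$ there is one interval. An interval of level $k-1$ is cut into intervals of level $k$ by successive exit times at scale $\rho_k$, the last piece being truncated. Let $n_k$ be the expected number of intervals of level $k$. Apply~\eqref{progress} conditionally at the start of each of them and sum. This gives $c_0\rho_k^2(n_k/2-n_{k-1})\le14\rho^2$, and hence $n_k\le C4^k$.

For an interval $J$ of level $k$ that starts in state $s'$, choose a heat polynomial $P_J$, depending only on $s'$ and $k$, within $CS8^{-k}$ of $f$ on $\N(s',20\rho_k)$. Let $P_J^-$ be the polynomial of the parent interval, or the constant $f(s)$ if $k=0$. By~\eqref{nest}, $|P_J-P_J^-|\le CS8^{-k}$ on $\N(s',\rho_k)$. Writing $\Delta_J$ for the increment over $J$, we have the identity
\[
f(s_\nu)-f(s)=\sum_{k=0}^K\ \sum_{J\text{ of level }k}\Delta_J(P_J-P_J^-)+\sum_{J\text{ of level }K}\Delta_J(f-P_J).
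\]
The polynomial $P_J-P_J^-$ is known at the start of $J$. By Lemma~\ref{exit}(ii), the conditional expectation of its increment has modulus at most $CS8^{-k}M(4^{-k}w)^{-1/5}$. So the double sum contributes at most $CSMw^{-1/5}\sum_k2^{-3k/5}$. The last sum contributes at most $CS8^{-K}n_K\le CSw^{-1/2}$. This proves~\eqref{sew}.

\emph{Step 3.} Apply~\eqref{sew} to $f_L$ and insert the result in~\eqref{reduce}. For $w$ too small for~\eqref{reduce} to apply, use $\mathcal E\le c_0/2$. We obtain $M\le C_L+C(M+1)/L$. A large absolute $L$ gives $M\le C$, and the theorem follows from~\eqref{sew}.
\end{proof}

\section{Homotopy Class of the Path and the Scaling Limit}\label{classes}

Let $Z$ be a set of interior sites of $D$. Almost surely $\gamma$ and $\gamma^*$ avoid $Z$, and so does the $SLE_6$ of any state. We write $[\,\cdot\,]_Z$ for the homotopy class with fixed endpoints in $\CC\setminus Z$. It is locally constant on curves avoiding $Z$. So by~\eqref{CN}, the law of $[\gamma^\eta]_Z$ converges in total variation to that of $[\gamma^*]_Z$.

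Lemma~\ref{content} has a simple consequence. Given a state $s$ and $m>0$, every subinterval of $[m/8,4m]$ of length $m/8$ contains a radius $\rho$ for which the crosscut $D_s\cap\partial V_s(\rho)$ lies in $B(x_s(m),Cw_s(m))$. Indeed, for large $C$ the discs of that lemma have a small sum of radii, and some semicircle avoids them all. We call such a crosscut a {\bf short semicircle}.

\begin{lemma}\label{regular}
Suppose that $V_s(m)\cap Z=\emptyset$. Put $x=x_s(m)$, $w=w_s(m)$ and
\[
S=\Big(\frac w{w+\dist(x,Z)}\Big)^{1/6}.
\]
Let $h$ be a function with values in $[0,1]$ on the classes of paths from $a_s$ to $b$. For $s'\in\N(s,m/4)$, let $f(s')$ be the expectation of $h$ for the path that goes from $a_s$ to $a_{s'}$ through $V_s(m)$ and then follows the $SLE_6$ of $s'$. Then $|f-f(s)|\le CS$. Moreover, for each $\rho\le m/4$, some heat polynomial is within $CS(\rho/m)^3$ of $f$ on $\N(s,\rho)$.
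\end{lemma}

\begin{proof}
Normalize $m=1$ and write $V=V_s$. Color the sites of $\eta\T$, and use the same colors for all states $s'$. By~\eqref{CN}, $f$ is the limit of the corresponding functions $f^\eta$. As there are finitely many states, it suffices to prove the bounds for $f^\eta$ with an additional error $o(1)$.

\emph{The outside.} Approximate a short semicircle of radius in $(1/2,3/4)$ by a simple crosscut $\Gamma\subset B(x,Cw)$ of the fine lattice. It cuts off a polygon $Q_0$ with $V(1/2)\subset Q_0\subset V(1)$. Reveal all sites on $\Gamma$ and beyond it. Beyond $\Gamma$, one interface joins $\Gamma$ to $b$, and every other interface that starts on $\Gamma$ returns to $\Gamma$. Let $E$ be the event that $\Gamma$ or one of the returning interfaces leaves $B(x,\dist(x,Z))$. By Lemmas~\ref{return} and~\ref{sixth}, $\PP(E)\le CS+o(1)$.

Off $E$, each returning interface is homotopic to an arc of $\Gamma$. Since $Q_0$ is simply connected and disjoint from $Z$, the value of $h$ is then determined by the revealed sites and does not depend on $s'$. This proves the first assertion. It also proves the second unless $\rho$ is small, which we now assume.

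\emph{Exploring inward.} Let $C_0$ be a large constant and let $j_*$ be the largest $j$ with $2^{-j}\ge C_0\rho$. Call a boundary edge \emph{active} if its ends have different colors and its midpoint is not $a_s$. For $1\le j\le j_*$ we obtain $Q_j$ from $Q_{j-1}$ as follows. As long as the inner triangle at some active edge is disjoint from $\overline{V(2^{-j})}$, reveal its third vertex and remove the triangle. If the polygon splits, keep the part containing $V(2^{-j})$ and reveal the other part entirely.

The interior sites of $Q_j$ are unrevealed, and $Q_j$ has an odd number of active edges. Each is within $\eta$ of $\overline{V(2^{-j})}$, and they are joined to $\Gamma$ by disjoint interfaces. Let $J$ be the first $j\ge1$ for which there are at most three, with $J=\infty$ if there is none. If $J>j\ge4$, five interfaces cross $V(1/4)\setminus V(2^{1-j})$, and between them lie four disjoint monochromatic crossings by interior sites. The existence of such crossings is independent of $E$. By (P2),
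\begin{equation}\label{tailJ}
\PP(E,\ J>j)\le CS\,2^{-10j/3}+o(1),\qquad0\le j\le j_*.
\end{equation}

Condition on everything revealed at stage $J\le j_*$. Put $Q=Q_J$ and $u=2^{-J}$, and let $s'\in\N(s,\rho)$. If $Q$ has one active edge, $h$ is determined. Suppose it has three, $e_1,e_2,e_3$, in counterclockwise order after $a_s$. Then $h$ takes one of two values, neither depending on $s'$, according to whether $a_{s'}$ is linked to $e_1$ or to $e_3$ in $Q\cap D_{s'}$. Let $p_Q(s')$ be the probability of the first alternative.

\emph{Claim: on $\N(s,\rho)$, the function $p_Q$ is within $C(\rho/u)^3+o(1)$ of a heat polynomial, uniformly in $Q$.} Let $\omega$ be the harmonic measure in $Q$ of the arc $e_1e_2e_3$, seen from $x_s(u/2)$. It is enough to consider sequences $\eta\to0$ along which $u$ is fixed and $\omega$ either stays bounded below or tends to zero.

In the first case, the three arcs into which $a_{s'},e_1,e_3$ divide $\partial(Q\cap D_{s'})$ have harmonic measures bounded below. For the two arcs at $a_{s'}$ this holds because $V(u)\subset Q$. For the third, reflection and Harnack's inequality bound its harmonic measure in $Q$ by $C\omega\rho/u\le\omega/2$ on $V(\rho)$, so at least $\omega/2$ remains in $Q\cap D_{s'}$. Thus the conformal radius in Theorem~\ref{observable}, measured in units of $\eta$, tends to infinity. By part (b) of that theorem, $p_Q$ is given by Cardy's formula up to $o(1)$, and Lemma~\ref{expansion}(b) proves the claim.

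In the second case, the length--area inequality gives crosscuts of $Q$ outside $V(u/2)$, with diameters tending to zero, that separate $e_1e_2e_3$ from $V(u/2)$. Suppose that two states have different links. For one of them there is a blue crossing from the arc $e_2e_3$ to the other blue arc. It must meet $\overline{V(\rho)}$, or it would be a crossing for both states. It therefore joins the small crosscut to a set at a fixed positive distance, which has probability $o(1)$ by RSW. So $p_Q$ is within $o(1)$ of a constant, and the claim is proved.

Now average the heat polynomials, using a constant off $E$ and zero on $E\cap\{J=\infty\}$. By~\eqref{tailJ}, the error is at most
\[
CS\sum_{j\le j_*}2^{-10j/3}(2^j\rho)^3+CS\rho^{10/3}+o(1)\le CS\rho^3+o(1).\qedhere
\]
\end{proof}

Fix a function $h$ with values in $[0,1]$ on the classes of paths from $a$ to $b$. Let $f_n$ be the expectation of $h$, given the first $n$ steps, for the path that follows $\gamma$ up to $a_n$ and continues as an $SLE_6$ in $(D_n,a_n,b)$. Then $f_0=\EE h([\gamma^*]_Z)$ and $f_{n_*}=h([\gamma]_Z)$.

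\begin{lemma}\label{onestep}
For every $n$, $|f_n-f_{n-1}|\le C\dist(a_n,Z)^{-1/6}$.
\end{lemma}

\begin{proof}
Use the same colors for the fine exploration paths of $D_{n-1}$ and $D_n$. Traced backward from $b$, they agree until they reach a fine triangle that meets $T_n$. The endpoints of each remaining piece can be joined, within its own polygon, through $B(a_n,3)$. By Lemmas~\ref{return} and~\ref{sixth}, both pieces stay in $B(a_n,\dist(a_n,Z))$, except with probability $C\dist(a_n,Z)^{-1/6}+o(1)$. When they do, the two full paths are homotopic. For $n=n_*$ the second path is trivial and the argument is the same.
\end{proof}

Call $Z$ {\bf $r$-sparse} if its points are at distance at least $r$ from each other and from $\partial D$.

\begin{theorem}\label{homotopy}
For every marked polygon and every $r$-sparse set $Z$ of interior sites, the total variation distance between the laws of $[\gamma]_Z$ and $[\gamma^*]_Z$ is at most $C|Z|\,r^{-1/6}$.
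\end{theorem}

\begin{proof}
We may assume that $r$ is large, and we must bound $|\EE f_{n_*}-f_0|$. Call $n$ a \emph{loss time} if $Z\cap D_n\ne Z\cap D_{n-1}$. There are at most $|Z|$ loss times, and $f_n$ is constant once $Z\cap D_n$ is empty. We divide the time until then into phases, and charge the error of each phase to a nearby loss time.

\emph{Step 1: phases.} Suppose a phase starts at time $\sigma$ in state $s$. Put
\[
m=\min_{z\in Z\cap D_s}|g_s(z)-W_s|,\qquad x=x_s(m),\qquad w=w_s(m).
\]
Let $\eps_0\le10^{-3}$ be a small absolute constant, and choose $w_1\ge1$ so that $w\ge w_1$ implies $w_s(\eps_0m)\ge w_0$. Let $S$ be as in Lemma~\ref{regular}.

If $w\ge w_1$, the phase is \emph{wide}, and it ends at the exit time at scale $\rho=\eps_0m$. Apply Lemma~\ref{regular} to $(s,m)$, and to $(s',m/2)$ for each $s'\in\N(s,2\rho)$. In view of~\eqref{nest} and~\eqref{stable}, this shows that during the phase $f_n$ is given by a function of the state that is $CS$-regular at $(s,\rho)$. By Theorem~\ref{sewing}, the conditional expectation of its increment is $O(Sw^{-1/5})$.

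If $w<w_1$, the phase is \emph{narrow}. Choose a short semicircle of radius in $[m/8,m/4]$, and end the phase at the first $n>\sigma$ for which $T_n$ meets its closure. Then $|a_n-x|\le C$, and the state at time $n-1$ lies in $\N(s,m/4)$. Lemmas~\ref{regular} and~\ref{onestep} give $|f_n-f_\sigma|\le C(1+\dist(x,Z))^{-1/6}$.

Let $v$ be the power of two with $v\le\max(w,1)<2v$. Let $y$ be a point of the grid $\eps_0v\mathbb Z^2$ nearest to $x$. We call $(v,y)$ the \emph{label} of the phase. In both cases, the conditional expectation of the increment of $f_n$ has modulus at most
\begin{equation}\label{phase}
C\,v^{-1/30}\,\big(v+\dist(y,Z)\big)^{-1/6}.
\end{equation}

\emph{Step 2: the expected number of phases with a given label is at most $C$ times the probability that there is one.} Each narrow phase with that label removes a new triangle within bounded distance of $y$, so there are boundedly many. In a wide phase, $\xi=g_s(y)-W_s$ lies within $m/2$ of $im$. By~\eqref{hull}, the logarithm of the conformal radius of $D_n$ at $y$ decreases during the phase by
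\[
4\Delta t\,(\im\xi)^2/|\xi|^4+O(\eps_0\Delta t/m^2).
\]
This has conditional expectation at least $c$, by Theorem~\ref{sewing}. The conformal radius never increases, and it is $\asymp v$ at the start and at the end of every such phase. So the sum of these decreases is bounded, and the assertion follows.

\emph{Step 3: given the past at the start of a phase with label $(v,y)$, with probability at least $c$ there is a later loss time $n$ with $|a_n-y|\le Cv$.} Let $z\in Z$ attain the minimum $m$. Let $X$ be the closure of the union of two short semicircles, with radii in $[m/8,m/4]$ and $[2m,4m]$, and of the preimage under $g_s$ of the vertical segment between their tops. Then $X$ is connected and lies in $B(x,u-2)$, where $u=Cv$. Give fresh independent colors to all sites not interior to $D_s$. With probability at least $c$, the resulting coloring has a blue circuit around $A(x,2u,3u)$ and a yellow circuit around $A(x,3u,4u)$. Assume that it does.

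Let $n_1$ and $n_2$ be the first and last times after $\sigma$ at which $T_n$ meets $X$. Then $z\in D_{n_1-1}$. By Lemma~\ref{return}, the path stays in $B(x,5u)$ between these two times. Let $n_3\ge n_2$ be the first time at which it ends or leaves $B(x,5u)$. If it leaves, it has crossed both circuits after time $n_2$. An edge of the blue circuit that it crosses must have a yellow site of $\partial D_s$ as an endpoint, and likewise with the colors exchanged. So the connected set $T_{n_2+1}\cup\dots\cup T_{n_3}$ meets both boundary arcs of $D_s$. It lies beyond the outer semicircle, and therefore separates $z$ from $b$. In either case $z\notin D_{n_3}$, and there is a loss time in $[n_1,n_3]$.

\emph{Step 4: summation.} By Steps 2 and 3, the expected number of phases with label $(v,y)$ is at most $C$ times the expected number of loss times with $|a_n-y|\le Cv$. For given $n$ and $v$ there are boundedly many such $y$. Summing~\eqref{phase} over $y$, and then over powers of two $v$, gives
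\begin{equation}\label{losses}
|\EE f_{n_*}-f_0|\le C\,\EE\sum_{\text{loss times }n}\dist(a_n,Z)^{-1/6}.
\end{equation}

For $z\in Z$ and $1\le R\le r/10$, let $Y$ be the number of loss times with $|a_n-z|\le R$. At all but one of them, a polygon containing another point of $Z$ is cut off. Its boundary is monochromatic and crosses $A(z,R+1,r/2)$. These polygons are disjoint, so a site lies on at most six of their boundaries. By Menger's theorem, the annulus has at least $(Y-1)/12$ disjoint crossings of one color. RSW and BK now give $\EE Y^{10}\le C$. If $Y>0$, the annulus is crossed in both colors. By H\"older's inequality and (P1),
\[
\EE Y\le C\,\PP(Y>0)^{9/10}\le C(R/r)^{1/5}.
\]
Since $\dist(a_n,Z)\ge1/2$, summing over powers of two $R\le r/10$ bounds~\eqref{losses} by
\[
C|Z|\Big(r^{-1/6}+\sum_RR^{-1/6}(R/r)^{1/5}\Big)\le C|Z|\,r^{-1/6}.\qedhere
\]
\end{proof}

\section{Convergence of the Exploration Path}\label{convergence}

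To pass from homotopy classes to curves, we must exclude long excursions that enclose no puncture. Near $\partial D$ there are no punctures, so we first show that monochromatic paths do not stay near the boundary for long. The next three lemmas hold for $\eta\T$, uniformly in $D$ and in $\eta\le1$.

\begin{lemma}\label{hugging}
The probability that some monochromatic path in $D\cap B(x,4d)$ has diameter at least $d$ and stays within distance $\ell$ of $\partial D$ tends to zero as $d/\ell\to\infty$, uniformly in $x$.
\end{lemma}

\begin{proof}
First fix $p,p'\in D$ with $|p-p'|\ge d\ge100\ell$, and consider curves in $D$ from $p$ to $p'$ that stay within $\ell$ of $\partial D$. Take a circle around $p$ of radius in $[d/4,3d/4]$. We claim that it has two points, depending only on the geometry, such that each of these curves passes within $4\ell$ of one of them.

Some arc of the circle is a crosscut of $D$ separating $p$ from $p'$. Its ends $q_1,q_2$ divide $\partial D$ into closed arcs $J$ and $J'$. Here $J$ contains a boundary point $\hat p$ nearest to $p$, and $J'$ contains one nearest to $p'$. A \emph{bridge} is a union of two radii, ending on $J$ and on $J'$, of a closed disc in $\overline D$ with radius in $[0,\ell]$. Every bridge meets the circle. By connectedness, each of our curves has a point with nearest boundary points in both $J$ and $J'$, and so it meets a bridge. Among the bridges whose end on $J$ lies between $q_i$ and $\hat p$, let $\chi_i$ be one for which that end is closest to $\hat p$ along $J$. It exists by compactness. Any other bridge of this family either meets $\chi_i$ or is separated from $p$ by $\chi_i$. Hence the curve passes within $2\ell$ of $\chi_1$ or $\chi_2$, which proves the claim.

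Use circles spaced $100\ell$ apart, and surround the two points of each by circuits of the opposite color. By RSW, a monochromatic curve of this kind exists with probability at most $Ce^{-cd/\ell}$. The same bound holds if the curve is only required to be monochromatic outside the $\ell$-neighborhoods of $p$ and $p'$.

Now put $d_k=4^{-k}d$ and $\ell_k=10^{-k}\ell$. Given a path as in the lemma, take the largest $k$ for which it has a subarc of diameter at least $d_k$ within distance $\ell_k$ of $\partial D$. Choose two points of this subarc at distance $d_k$. By maximality, within $d_{k+1}$ of each there is a point of the subarc farther than $\ell_{k+1}$ from $\partial D$. Join these to the nearest points $p,p'$ of $\ell_{k+2}\mathbb Z^2$. A union bound over $k,p,p'$ bounds the probability by $\sum_{k\ge0}C(d/\ell_k)^4e^{-cd_k/\ell_k}$, which tends to zero.
\end{proof}

For $r\ge2$ a power of two, let $Z_r$ be the set of sites of $r\T$ in $D$ at distance at least $r/10$ from $\partial D$. Then $Z_r$ is $(r/10)$-sparse, $Z_{2r}\subset Z_r$, and $|Z_r|\le CNr^{-2}$, where $N$ is the number of triangles of $\T$ in $D$. A cluster {\bf catches} a point if it contains that point or contains a closed path winding around it.

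\begin{lemma}\label{catch}
Call $x$ bad if some monochromatic path in $D$ crosses $A(x,Lr,2Lr)$ while its cluster in $D\cap B(x,3Lr)$ catches no point of $Z_r$. The probability that $x$ is bad tends to zero as $L\to\infty$, uniformly in $x$ and $r$.
\end{lemma}

\begin{proof}
Put $\ell=\sqrt L\,r$. By Lemma~\ref{hugging}, we may assume that every crossing has a point farther than $\ell$ from $\partial D$. It then crosses, in the short direction, one of $O(L)$ fixed axis-parallel rectangles with sides $\ell/100$ and $3\ell/100$, all at distance at least $\ell/2$ from $\partial D$. Consider blue left-right crossings of one such rectangle. The other cases are similar.

Reveal successively the lowest disjoint blue crossings $\pi_1,\pi_2,\dots$ Their expected number is bounded, and every blue crossing meets one of them. Given $\pi_j$, the sites above it are unrevealed. Take $c\sqrt L$ vertical lines through sites of $r\T$, at distance at least $20r$ from each other and from the vertical sides. On each, let $z$ be the lowest site of $r\T$ that is not below the highest point of $\pi_j$ on that line. Independently for each $z$, with probability at least $c$, there is a circuit around $A(z,2r,4r)$ all of whose sites above $\pi_j$ are blue. This circuit meets $\pi_j$. Then either $z\in\pi_j$, or the face of their union that contains $z$ has a blue boundary attached to $\pi_j$. In both cases $z$ is caught. The total probability of failure is at most $CLe^{-c\sqrt L}$.
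\end{proof}

\begin{lemma}\label{pinning}
In any coupling of $\gamma$ and $\gamma^\eta$,
\[
\PP\big([\gamma]_{Z_r}=[\gamma^\eta]_{Z_r}\ \text{ and }\ \dd(\gamma,\gamma^\eta)>Cr\log r\big)\le CNr^{-3}.
\]
\end{lemma}

\begin{proof}
Move each site of $r\T$ not in $Z_r$, by less than $r/9$, to a generic point outside $\overline D$. This deforms $r\T$ into a triangulation with edges shorter than $2r$. These edges meet $D\setminus Z_r$ in finitely many disjoint open segments, the \emph{gates}, whose ends are in $Z_r\cup\partial D$. The gates divide $D\setminus Z_r$ into cells of diameter at most $2r$. The universal cover of $D\setminus Z_r$ is a plane, and each lifted gate divides it in two. A \emph{detour} of a path is a subarc whose lift has both ends on one lifted gate and is otherwise disjoint from it.

Suppose that the two paths are homotopic in $\CC\setminus Z_r$ and have no detour of diameter greater than $\Lambda$. They are homotopic in $\overline D\setminus Z_r$, which is a retract, so they have lifts with the same ends. Cut each lift at its first visits to the successive lifted gates separating these ends. Corresponding pieces stay in the closure of the same lifted cell, except during detours. Hence $\dd(\gamma,\gamma^\eta)\le2\Lambda+2r$.

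It remains to bound the probability of a long detour for one path. Let $L$ be a large constant. A lifted detour and a segment of its gate enclose a compact disc $\mathcal D$ in the cover. Away from the gate, the sites bordering the detour on the side of $\mathcal D$ lift into $\mathcal D$, and so they are interior sites. If the detour has diameter greater than $\Lambda\ge100Lr$, these sites contain a monochromatic path $\pi$ of diameter at least $\Lambda/4$, at distance at least $10Lr$ from the gate.

A monochromatic path in $D$ that starts on $\pi$ and avoids the gate cannot cross the detour. So its lift stays in $\mathcal D$. As $\mathcal D$ is compact, such a path cannot reach $Z_r$. Nor can it close up after winding around a point of $Z_r$, since repeating it would give infinitely many lifts of one site in $\mathcal D$. Thus every point of the grid $\frac12Lr\mathbb Z^2$ within distance $Lr$ of $\pi$ is bad.

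On this grid, badness has a range of dependence that does not depend on $L$. Fix $L$ by Lemma~\ref{catch} so that bad points are sufficiently rare. Counting self-avoiding paths of bad points, from at most $CN$ starting points, bounds the probability of the detour by $CNe^{-c\Lambda/r}$. Take $\Lambda=Cr\log r$.
\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{upper}
There is an absolute constant $C$ such that, for every marked polygon $(D,a,b)$ made of $N$ triangles, the exploration path $\gamma$ and the chordal $SLE_6$ trace $\gamma^*$ admit a coupling in which
\[
\PP\big(\dd(\gamma,\gamma^*)>r\log r\big)\le CNr^{-13/6}\qquad\text{for all }r\ge2.
\]
In this coupling $\EE\,\dd(\gamma,\gamma^*)\le CN^{6/13}\log(2N)$.
\end{theorem}

\begin{proof}
The classes $[\,\cdot\,]_{Z_r}$, $r=2,4,8,\dots$, give successively coarser partitions of the set of paths. Couple $\gamma$ and $\gamma^\eta$ by matching as much mass as possible within the classes of the finest partition, then as much of the remaining mass as possible within those of the next, and so on (compare~\cite{goldstein}). For each $r$, the probability that the classes differ is then their total variation distance. By Theorem~\ref{homotopy}, this is at most $CNr^{-13/6}+o(1)$ as $\eta\to0$. With Lemma~\ref{pinning},
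\[
\limsup_{\eta\to0}\PP\big(\dd(\gamma,\gamma^\eta)>Cr\log r\big)\le CNr^{-13/6}.
\]
By~\eqref{CN} these couplings are tight. Any subsequential limit is a coupling of $\gamma$ and $\gamma^*$ that satisfies the same bound for all powers of two $r$. Changing $r$ by a bounded factor gives the first assertion. The second follows by integration.
\end{proof}

The last theorem shows that Theorem~\ref{homotopy} is sharp, and that Theorem~\ref{upper} is sharp up to the logarithm. Note that its polygon has $N\le CMr^2$ triangles, so that $Mr^{-1/6}\ge cNr^{-13/6}$.

\begin{theorem}\label{lower}
For all $r\ge C$ and integers $M\ge1$, there is a marked polygon of diameter at most $Cr\sqrt M$ in which every coupling satisfies
\[
\PP\big(\dd(\gamma,\gamma^*)>r\big)\ge c\min(1,Mr^{-1/6}).
\]
The same lower bound holds for the total variation distance between $[\gamma]_Z$ and $[\gamma^*]_Z$, for some $r$-sparse $Z$ with $|Z|\le M$.
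\end{theorem}

\begin{proof}
Let $L$ be an integer, to be fixed below. All shapes are understood as lattice approximations. A \emph{chamber} is the square $[-10r,10r]^2$ with the half-strip $\{\re z\le0,\ |\im z|\le100\}$ removed. Inside the half-strip, a \emph{passage} runs from $-L$ to the origin, where it opens into the chamber. It consists of the two rows of triangles adjacent to the real axis. So it has width $\sqrt3$, and it has $L$ sites that every path of interior sites through it must use. A \emph{corridor} of width about $10$ enters the half-strip from the left, makes a U-turn near $-L$, and leaves again. The passage opens onto the outer side of the turn.

Place $M$ translates of this arrangement in a square array with spacing $100r$. Join their corridors into a single corridor from $a$ to $b$, running up the left side of each column and down its right side. The result is a polygon in which the inner wall of every turn is yellow, while the passages and chambers have blue walls. In the $i$th chamber, let $z_i$ be the site nearest to the translate of $5r$, and let $J_i$ be the horizontal segment from $z_i$ to the right wall. Put $Z=\{z_i\}$. The homotopy class determines whether $z_i$ is on the yellow side of the path, and if it is, the path meets $J_i$.

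Let $Y_i$ be the event that a yellow path runs from the inner wall of the $i$th turn, through the turn, the passage and the chamber, to a yellow circuit around $z_i$. These events are independent, and $Y_i$ puts $z_i$ on the yellow side. The extremal distance along the passage is $L/\sqrt3+O(1)$. In the chamber, the extremal distance from the mouth of the passage to radius $r$ is $\frac1{2\pi}\log r+O(1)$. By (P2), and gluing crossings with the RSW and Harris inequalities, on the fine lattice
\[
\liminf_{\eta\to0}\PP(Y_i)\ge q:=c\,e^{-\pi L/(3\sqrt3)}\,r^{-1/6}.
\]
Decreasing $M$ if necessary, we may assume that $Mq\le1$. By~\eqref{CN}, with probability at least $1-(1-q)^M\ge Mq/2$, the curve $\gamma^*$ has some $z_i$ on its yellow side and meets $\bigcup_iJ_i$.

Now consider the lattice $\T$. Let $p$ be the probability of a yellow path in the chamber from the mouth to radius $3r$. It does not depend on $L$. If $\gamma$ comes within distance $r$ of $J_i$, such a path exists and the $L$ sites of the passage are yellow. This has probability at most $2^{-L}p$.

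We claim that $p\le Cr^{-1/6}$. In the polygon with $M=L=1$, the RSW and Harris inequalities give $\PP(Y_1)\ge cp$ on $\T$. By Lemma~\ref{sixth}, $z_1$ is on the yellow side of $\gamma^*$ with probability at most $Cr^{-1/6}$. By Theorem~\ref{homotopy} the same is true for $\gamma$, which proves the claim.

Since $\pi/(3\sqrt3)<0.61<\log2$, we can fix an absolute $L$ with $2^{-L}p\le q/4$. Then $\gamma$ comes within distance $r$ of $\bigcup_iJ_i$ with probability at most $Mq/4$. Both quantities in the theorem are therefore at least $Mq/4$.
\end{proof}

\begin{corollary}\label{rates}
Let $\mathsf W(\delta)$ and $\mathsf P(\delta)$ be the suprema of the $L^1$ Wasserstein and Prokhorov distances between the laws of $\gamma$ and $\gamma^*$, for the metric $\dd$, over all marked polygons of $\delta\T$ of diameter at most one. For small $\delta$,
\[
c\,\delta^{1/13}\le\mathsf W(\delta)\le C\delta^{1/13}\log\frac1\delta,\qquad
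c\,\delta^{1/19}\le\mathsf P(\delta)\le C\delta^{1/19}\log\frac1\delta.
\]
\end{corollary}

\begin{proof}
Rescale to mesh one, so that $N\le C\delta^{-2}$. The upper bounds follow from Theorem~\ref{upper}, with $r=\delta^{-18/19}$ in the second case. For the lower bounds, apply Theorem~\ref{lower} with $M=\lfloor c(r\delta)^{-2}\rfloor$, taking $r=\delta^{-12/13}$ and $r=\delta^{-18/19}$ respectively.
\end{proof}

\appendix
\refstepcounter{section}
\section*{Appendix \thesection: Estimates for Conformal Maps}

The first lemma follows the argument of~\cite[Sect.~2]{grs}, keeping track of the dependence on $R$.

\begin{lemma}\label{content}
Let $\phi$ map $\DD$ conformally onto a Jordan domain, and let $R\ge w=|\phi'(0)|$. The set $\{\zeta\in\overline\DD:|\phi(\zeta)-\phi(0)|\ge R\}$ can be covered by finitely many discs $B(\xi_j,\ell_j)$ with $|\xi_j|=1$ and $\sum_j\ell_j^{1/3}\le C(w/R)^{1/6}$.
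\end{lemma}

\begin{proof}
Normalize $\phi(0)=0$ and $w=1$, and write $R=4^{k_0}$. We may assume that the real number $k_0$ is large. For a dyadic arc $I$ of generation $k\ge0$, let $\zeta_I$ be its midpoint multiplied by $1-2^{-k}$, and put $d_I=2^{-k}|\phi'(\zeta_I)|$. Call $I$ \emph{large} if $d_I\ge\eps R\,2^{-|k-k_0|/10}$, where $\eps$ is a small absolute constant. Since $d_I\le C4^k$ by Koebe's theorem, large arcs have $k\ge k_0-C$.

Consider the maximal large arcs and their boxes $\{t\xi:\xi\in I,\ 1-2^{-k}\le t\le1\}$. Integration along radii gives $|\phi|\le C\eps R<R/2$ outside these boxes, and also at their points $\zeta_I$. For the maximal large arcs of generation $k$, the discs $B(\phi(\zeta_I),c\eps R\,2^{-|k-k_0|/10})$ are disjoint by Koebe's theorem, and they lie in $B(0,R)$. So there are at most $C2^{|k-k_0|/5}$ of them. Cover each box by a disc of radius $C2^{-k}$. Then
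\[
\sum_j\ell_j^{1/3}\le C\sum_{k\ge k_0-C}2^{|k-k_0|/5-k/3}\le C2^{-k_0/3}=CR^{-1/6}.
\]
Finitely many discs suffice by compactness.
\end{proof}

\begin{lemma}\label{whitney}
In the notation of the proof of Theorem~\ref{observable}, if $R\ge2$ then
\[
\sum_T\vartheta_T^{-7/9}\,\omega_T\,d_T^{-2}\le C\log R.
\]
\end{lemma}

\begin{proof}
Let $I_T$ be the set of $\xi\in\partial\DD$ with $|\xi-\zeta(c_T)|\le C\omega_T$ and $|\phi(\xi)-c_T|\le Cd_T$. By Beurling's estimate, it has harmonic measure at least $1/2$ from $\zeta(c_T)$, and hence length at least $c\omega_T$. Therefore
\[
\vartheta_T^{-7/9}\omega_T\le C\int_{I_T}|1-\xi^3|^{-7/9}\,|d\xi|.
\]
Consider the triangles with $d\le d_T<2d$. A point $\xi$ lies in $I_T$ for at most $Cd^2$ of them, so they contribute at most $C$ to the sum.

For $d\ge R$ we can do better. At most $Cd^2$ of these triangles lie within a large constant times $d$ of $\phi(0)$. Each has $\vartheta_T\ge\omega_T$, and $\omega_T\le C(R/d)^{1/2}$ by Koebe's theorem. For the others, $\phi(I_T)$ lies outside $B(\phi(0),d)$, so the union of the sets $I_T$ has length at most $C(R/d)^{1/2}$. Both groups contribute at most $C(R/d)^{1/9}$. Since $d_T\ge1/4$, summing over powers of two $d$ completes the proof.
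\end{proof}

In the last lemma, $K$ is a hull of radius $\rho$ with $G$ and $t$ as in~\eqref{hull}, the point $a\in\overline{B(0,\rho)}$ is on the boundary of $\HH\setminus K$, and $W=G(a)$. Recall that $\Phi$ maps $\HH$ onto $\triangle$, with $\Phi'(z)$ a constant times $(z(1-z))^{-2/3}$.

\begin{lemma}\label{expansion}
\emph{(a)} Let $y>0$, $\arg z\in[\pi/4,\pi]$ and $\min(y,|z|)\ge R\ge100\rho$. Then
\[
\Phi\Big(\frac{G(z)-W}{G(y)-W}\Big)=\Phi\Big(\frac zy\Big)+\kappa\Big[W+\frac13\Big(\frac1y+\frac1z\Big)(W^2-6t)\Big]+O\Big(\frac{\rho^3}{R^3}\Big),
\]
where $\kappa=\Phi'(z/y)(z-y)/y^2=O(1/R)$.

\noindent\emph{(b)} Let $Q\subset\HH$ be a Jordan domain containing $\HH\cap B(0,u)$, with boundary points $e_1,e_2,e_3$ outside $B(0,u)$, in counterclockwise order after $0$. Let $\rho\le cu$. There is a heat polynomial $P$, independent of $K$ and $a$, such that Cardy's formula for $(Q\setminus K;a,e_1,e_2,e_3)$ equals $P(W,t)+O(\rho^3/u^3)$.
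\end{lemma}

\begin{proof}
(a) The function $\Theta(v)=\Phi(e^v)$ has bounded derivatives of orders one to three on $\{\pi/8\le\im v\le\pi\}$. At $v=\log(z/y)$ it satisfies $\Theta''/\Theta'=-\frac13(z+y)/(z-y)$. By~\eqref{hull},
\[
\log\frac{G(z)-W}{G(y)-W}=v+\Big(\frac1y-\frac1z\Big)\Big[W+\Big(\frac1y+\frac1z\Big)\Big(\frac{W^2}2-2t\Big)\Big]+O\Big(\frac{\rho^3}{R^3}\Big).
\]
Taylor's formula for $\Theta$ gives the result, with $\kappa=\Theta'(v)(1/y-1/z)$.

(b) Take $u=1$. Let $\psi$ map $Q$ onto $\HH$ with $\psi(e_2)=\infty$ and $\psi(z)=z+\alpha z^2+\cdots$ near $0$. By reflection, $\psi$ is univalent in $\DD$. So $|\alpha|\le2$, $\psi(e_1)\ge1/4$ and $\psi(e_3)\le-1/4$. Let $\tilde G,\tilde t,\tilde W$ be the data of the hull $\psi(K)$ with the point $\psi(a)$. The map $H=\tilde G\circ\psi\circ G^{-1}$ extends holomorphically to $B(0,1/2)$, and $\tilde W=H(W)$. On $|z|=1/4$, \eqref{hull} gives
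\[
H(z)=\psi(z)-\frac{2t\,\psi'(z)}z+\frac{2\tilde t}{\psi(z)}+O(\rho^3).
\]
Integrating over this circle shows that $\tilde t=t+O(\rho^3)$. By the maximum principle, $H=\psi+2t(1/\psi-\psi'/z)+O(\rho^3)$ throughout $B(0,1/4)$. Since $1/\psi-\psi'/z=-3\alpha+O(|z|)$, we get
\[
\tilde W=W+\alpha(W^2-6t)+O(\rho^3),\qquad\tilde W^2-6\tilde t=W^2-6t+O(\rho^3).
\]
Cardy's formula is a fixed affine function of the left side of (a) for the hull $\psi(K)$, with $y=\psi(e_1)$ and $z=\psi(e_3)$. Substituting the last display proves (b).
\end{proof}

\end{document}
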